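# Infinitely many composite numbers pass the Baillie–PSW test

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that for every large $k$ there are squarefree integers $n$ with exactly $k$ prime factors such that $n\equiv p^k \pmod{p^2-1}$ for every prime $p\mid n$. We deduce that at least $X^c$ composite numbers up to $X$ pass the Baillie–PSW primality test, including its strengthened form of 2021. We also answer a question of Williams and show that there are infinitely many Carmichael numbers of order 2. The proof extends the method of Larsen and Wright for fusing families of primes. It quotes two theorems from 2026 preprints: the Dickman law for $p-1$ and the quasi-Riemann hypothesis for number fields.

## 1. Introduction

The Baillie–PSW test [BW, PSW] combines a strong Fermat test to base 2 with a strong Lucas test whose discriminant $D$ satisfies $(D/n)=-1$. It is widely used in computer algebra systems. Whether any composite number passes it has been open since 1980.

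**Previous results.** No composite below $2^{64}$ passes [BFW]. Pomerance [Po] argued heuristically that infinitely many do. Baillie, Fiori and Wagstaff [BFW] strengthened the test and extended this heuristic to their version.

The heuristic uses Carmichael numbers $n$ with $p+1\mid n+1$ for all $p\mid n$. Williams [Wi] asked in 1977 whether such numbers exist, and none was known. Each condition alone has infinitely many squarefree composite solutions: $p-1\mid n-1$ by Alford, Granville and Pomerance [AGP], and $p+1\mid n+1$ by Wright [Wr].

Grantham [Gr] constructed infinitely many Frobenius pseudoprimes, but his have $(D/n)=+1$. Howe [Ho] studied Carmichael numbers of order 2, that is, squarefree composite $n$ with $n\equiv1$ or $p\pmod{p^2-1}$ for each $p\mid n$. He gave examples and a heuristic argument for their infinitude.

**New results.**

**Theorem 1.** *There is an absolute constant $B$ with the following property. Let $k$ be a sufficiently large integer and put $x=k^B$. Colour the primes in $(x/\log x,x]$ with at most $(\log x)^{100}$ colours. Then at least $k^k$ integers $n$ are products of $k$ distinct such primes of one colour and satisfy*
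$$n\equiv p^k\pmod{p^2-1}\qquad\text{for every prime }p\mid n.$$

**Theorem 2.** *There is $c>0$ such that, for all large $X$, each of the following sets has at least $X^c$ elements up to $X$:*

1. *the composite numbers that pass the Baillie–PSW test and the strengthened test of [BFW];*
2. *the Carmichael numbers $n$ with $p+1\mid n+1$ for all $p\mid n$;*
3. *the Carmichael numbers $n$ with $p^2-1\mid n-1$ for all $p\mid n$.*

Two of our lemmas also give a short proof of Erdős's conjecture [Er] on the number $C(X)$ of Carmichael numbers up to $X$. The best bound I know in the literature is $C(X)\ge X^{0.3389}$, due to Lichtman [Li].

**Theorem 3.** $C(X)=X^{1-o(1)}$.

**Method.** The construction of [AGP] uses one family of primes whose shifts share a large common factor. Larsen [La] and Larsen and Wright [LW] fuse two such families. They choose the common factors generically, so that each family is well distributed modulo the other's factor. Character sums then give products in a prescribed residue class, with control of the number of prime factors.

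We fuse a growing number of overlapping families. We first find many primes with $p-1$ smooth and $p+1=ma_1\cdots a_t$, where $m$ is fixed and every $a_j$ is large. We then restrict each $a_j$ to $N$ random values, each of which is the common factor of one family. About $N^t$ primes survive, while the least common multiple of their values $p^2-1$ has logarithm only about $N$. Characters modulo each common factor are controlled by the primes outside its family.

**Notation.** The letters $p,q,r,\ell$ denote primes. $P^+(n)$ is the largest prime factor of $n$, $\Omega(n)$ counts prime factors with multiplicity, and $\rho$ is Dickman's function. The *$I$-part* of $n$ is its largest divisor composed of primes in $I$. We write $\mathbb E_{\mathcal P}\chi=|\mathcal P|^{-1}\sum_{p\in\mathcal P}\chi(p)$. Throughout, $x$ is large and
$$\xi=(\log x)^{1/3},\qquad z=e^{5\xi}.$$

## 2. Quoted results

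The first two results come from recent preprints and are used as black boxes.

**(A)** (OpenAI [O1, Theorem 1.1 and the consequence stated after it].) For each fixed $u\ge1$,
$$\#\{p\le x:P^+(p-1)\le x^{1/u}\}\sim\rho(u)\,x/\log x.$$

**(B)** (Cureton and Thorner [CT, Theorem 1.1], extending [O2]; Liu [Liu] gives a larger region.) For every number field $K$, the function $\zeta_K(s)$ has no zero with $\operatorname{Re}s>31/32$. In particular, the same holds for every Dirichlet $L$-function.

The next two are classical.

**(C)** (Bombieri–Vinogradov for smooth numbers; see [FT].) Fix $u\ge1$ and $A>0$. Let $\mathcal S=\{n\le x:P^+(n)\le x^{1/u}\}$ and
$$E(d)=\max_{(a,d)=1}\Big|\#\{n\in\mathcal S:n\equiv a \ (\mathrm{mod}\ d)\}-\frac{\#\{n\in\mathcal S:(n,d)=1\}}{\varphi(d)}\Big|.$$
Then $\sum_{d\le x^{2/5}}E(d)\ll_{u,A}x(\log x)^{-A}$.

**(D)** (Upper bound sieve [IK, Lemma 6.3].) There are weights $|\lambda_d|\le1$, supported on squarefree $d\le x^{2/5}$ composed of odd primes up to $x^{1/10}$, with $\lambda_1=1$ and $\sum_{d\mid n}\lambda_d\ge0$ for all $n$. They satisfy
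$$\sum_d\lambda_dg(d)\ll\prod_{2<r\le x^{1/10}}(1-g(r))$$
uniformly over multiplicative $g$ with $0\le g(r)\le\min(1/2,\,2/(r-1))$.

We use (B) only through the following standard consequence.

**Lemma 4.** *Let $Y\ge2$. The following hold with absolute implied constants.*

(i) *For every character $\chi$ modulo $f$,*
$$\sum_n\Lambda(n)\chi(n)e^{-n/Y}=1_{\chi\text{ principal}}\,Y+O(Y^{0.97}\log 2f).$$

(ii) *Let $K/\mathbb Q$ be Galois of degree $d$. The number of primes $q\le Y$ that split completely in $K$ is*
$$\ll \frac Yd+Y^{0.97}\Big(\log 2d+\sum_{r\text{ ramified}}\log r\Big).$$

*Proof.* Let $\Delta$ be the absolute value of the discriminant of $K$. Mellin inversion gives
$$\sum_{\mathfrak a}\Lambda_K(\mathfrak a)e^{-N\mathfrak a/Y}=-\frac1{2\pi i}\int_{(2)}\frac{\zeta_K'}{\zeta_K}(s)\,\Gamma(s)Y^s\,ds.$$
Move the contour to $\operatorname{Re}s=0.97$. By (B), every zero is at distance at least $1/800$ from this line. The usual zero count and partial fraction formula [LO, Lemmas 5.4 and 5.6] therefore bound $\zeta_K'/\zeta_K$ on it by $O(\log\Delta+d\log(|s|+2))$. So the sum is $Y+O(Y^{0.97}(\log\Delta+d))$.

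Each completely split $q\le Y$ contributes $\gg d$ to the sum. Also $d^{-1}\log\Delta\le\log d+\sum_{r\text{ ramified}}\log r$ by [Se, Proposition 6]. This proves (ii). The same contour shift for $L(s,\chi)$ proves (i). ∎

## 3. Two lemmas on characters

**Lemma 5 (products).** *Let $M\mid L$ and let $\tau$ be a unit modulo $L$. Let $\mathcal P$ be a finite set of primes not dividing $L$, all congruent to $\tau$ modulo $M$. Suppose that $|\mathbb E_{\mathcal P}\chi|\le1-\eta$ for every character $\chi$ modulo $L$ that is not induced from a character modulo $M$, where $0<\eta\le1$.*

*If $(k-2)\eta\ge\log4L$ and $|\mathcal P|\ge4k^2$, then at least $|\mathcal P|^k/(2L\,k!)$ subsets of $\mathcal P$ of size $k$ have product congruent to $\tau^k$ modulo $L$.*

*Proof.* Choose $p_1,\dots,p_k\in\mathcal P$ independently and uniformly. For a unit $g$ and $j\in\{k-2,k\}$,
$$\varphi(L)\Pr(p_1\cdots p_j\equiv g \bmod L)=\sum_{\chi\bmod L}\bar\chi(g)(\mathbb E_{\mathcal P}\chi)^j.$$
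The characters induced from modulus $M$ contribute $\varphi(M)$ if $g\equiv\tau^j\pmod M$, and $0$ otherwise. The others contribute at most $Le^{-\eta j}\le1/4$ in absolute value.

Put $\kappa=\varphi(M)/\varphi(L)\ge1/L$. The event $p_1\cdots p_k\equiv\tau^k$ has probability at least $3\kappa/4$. For $a\ne b$, condition on $p_a,p_b$ and use $j=k-2$. This shows that the event occurs together with $p_a=p_b$ with probability at most $5\kappa/(4|\mathcal P|)$. Hence it occurs with all the primes distinct with probability at least $\kappa/2$. ∎

**Lemma 6 (pruning).** *Let $z<w\le x^{1/400}$, and let $M\le x^{1/50}$ have no prime factor in $(z,w]$. Let $\mathcal Q_0$ be a set of at least $e^{-2\xi}x/M$ primes in $(x/\log x,x]$, all in one class $c$ modulo $M$.*

*Then there are $\mathcal Q\subseteq\mathcal Q_0$ with $|\mathcal Q|\ge|\mathcal Q_0|/2$, and an integer $L_1$ composed of primes in $(z,w]$, such that:*

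- *$\log L_1\le w\log x$;*
- *the $(z,w]$-part of $p^2-1$ divides $L_1$ for every $p\in\mathcal Q$;*
- *$|\mathbb E_{\mathcal Q}\chi|\le1/3$ for every nonprincipal $\chi$ modulo $L_1$.*

*Proof.* Let $L_0$ be the product, over primes $r\in(z,w]$, of the largest power of $r$ not exceeding $x+1$. Then $\log L_0\le w\log x$. The $(z,w]$-part of $p^2-1$ divides $L_0$ for all $p\le x$.

Let $\mathcal E$ be the set of nonprincipal $\chi$ modulo $L_0$ with $|\mathbb E_{\mathcal Q_0}\chi|\ge1/4$. We bound $|\mathcal E|$ by the Halász–Montgomery argument. For suitable $b_\chi$ of absolute value 1, Cauchy–Schwarz gives
$$\frac{|\mathcal E|^2|\mathcal Q_0|}{16}\le\sum_{p\in\mathcal Q_0}\Big|\sum_{\chi\in\mathcal E}b_\chi\chi(p)\Big|^2\le\sum_{n\equiv c\ (M)}\Lambda(n)e^{-n/x}\Big|\sum_{\chi\in\mathcal E}b_\chi\chi(n)\Big|^2.$$
Expand the square and detect the congruence with characters modulo $M$. Since $(M,L_0)=1$, Lemma 4(i) bounds the right side by
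$$\ll|\mathcal E|\,x/\varphi(M)+|\mathcal E|^2x^{0.97}w\log x.$$
As $|\mathcal Q_0|\ge x^{0.98-o(1)}$, the second term is $o(|\mathcal E|^2|\mathcal Q_0|)$. Hence $|\mathcal E|\ll e^{2\xi}\log x$.

For each $\chi\in\mathcal E$ choose a prime $r_\chi$ dividing its conductor. Obtain $L_1$ from $L_0$ by removing all powers of these primes. Obtain $\mathcal Q$ from $\mathcal Q_0$ by deleting every $p$ for which some $r_\chi$ divides $p^2-1$. The number deleted is
$$\ll|\mathcal E|\,\frac{x}{Mz}\ll e^{-3\xi}\,\frac{x\log x}{M}=o(|\mathcal Q_0|).$$
A nonprincipal $\chi$ modulo $L_1$ induces a character modulo $L_0$ outside $\mathcal E$. So $|\mathbb E_{\mathcal Q}\chi|\le1/4+o(1)$. ∎

The classical bound $\sum_{n\le x}(3/2)^{\Omega(n)}\ll x(\log x)^{1/2}$ gives
$$\#\{p\le x:\ p\le x/\log x\ \text{ or }\ \Omega(p^2-1)>\xi\}=o(x/\log x).\tag{1}$$
For every other prime $p\le x$, the $[2,z]$-part of $p^2-1$ is at most $z^\xi=x^{o(1)}$.

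**Proof of Theorem 3.** Fix $u\ge400$. For a large integer $k$, put $w=\sqrt k$ and $x=w^u$. By (A), there are $\gg_u x/\log x$ primes $p\le x$ outside the set in (1) with $P^+(p-1)\le w$.

Classify them by the $[2,z]$-part $M=x^{o(1)}$ of $p-1$. Since $\sum_{M\le x}1/M\ll\log x$, some $M$ occurs at least $e^{-2\xi}x/M$ times. Lemma 6 gives a set $\mathcal Q$ of $x^{1-o(1)}$ primes with $p-1\mid L:=ML_1$, where $\log L=o(k)$.

Apply Lemma 5 with $\tau=1$ and $\eta=2/3$. By Korselt's criterion the resulting products are Carmichael numbers, so
$$C(x^k)\ge\frac{|\mathcal Q|^k}{2L\,k!}\ge (x^k)^{1-2/u-o(1)}.$$
Consecutive values of $\log x^k=\frac u2k\log k$ have ratio tending to 1, and $u$ is arbitrarily large. The theorem follows. ∎

## 4. Primes with $p-1$ smooth and many large factors in $p+1$

It is essential that the constant in the next lemma does not depend on $u$.

**Lemma 7.** *There is an absolute constant $C_0$ with the following property. Fix $u\ge1$ and $0<\alpha<\beta\le1/10$. For large $x$, at most*
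$$C_0\,\frac\alpha\beta\,\rho(u)\,\frac x{\log x}$$
*primes $p\le x$ have $P^+(p-1)\le x^{1/u}$ and no prime factor of $p+1$ in $(x^\alpha,x^\beta]$.*

*Proof.* For odd $r\le x^{1/10}$, put $\mathcal C_r=\{-1,-2\}$ if $r\in(x^\alpha,x^\beta]$, and $\mathcal C_r=\{-1\}$ otherwise. These are reduced classes modulo $r$.

If $p>x^{1/10}$ is counted, then $n=p-1$ lies in the set $\mathcal S$ of (C) and avoids every $\mathcal C_r$. By (D), the number of such $n$ is at most
$$\sum_d\lambda_d\,\#\{n\in\mathcal S: n\bmod r\in\mathcal C_r\text{ for all } r\mid d\}=\sum_{n\in\mathcal S}\sum_d\lambda_dg_n(d)+O\Big(\sum_{d\le x^{2/5}}2^{\omega(d)}E(d)\Big).$$
Here $\omega(d)$ counts distinct prime factors, and $g_n$ is multiplicative with $g_n(r)=|\mathcal C_r|/(r-1)$ for $r\nmid n$ and $g_n(r)=0$ for $r\mid n$. The error is $O_u(x/\log^2x)$, by Cauchy–Schwarz, (C), and the trivial bound $E(d)\ll x/\varphi(d)$.

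Each $n\le x$ has at most $1/\alpha$ prime factors above $x^\alpha$. So (D) and Mertens' theorem give, for large $x$,
$$\sum_d\lambda_dg_n(d)\ll\frac{\alpha}{\beta\log x}\cdot\frac n{\varphi(n)},$$
with an absolute implied constant. Finally, $n/\varphi(n)=\sum_{e\mid n}\mu^2(e)/\varphi(e)$. Dickman's theorem and dominated convergence give
$$\frac1x\sum_{n\in\mathcal S}\frac n{\varphi(n)}\longrightarrow\rho(u)\sum_{e\ge1}\frac{\mu^2(e)}{e\varphi(e)},$$
and the last sum is an absolute constant. ∎

We now fix the absolute constants
$$T=2000^{100},\qquad t=3T,\qquad\varepsilon=\min\Big(\frac1{10},\frac1{4C_0t}\Big),\qquad B=\varepsilon^{-t-1},\qquad u=TB.$$
Let $k$ be large, let $x=k^B$, and fix a colouring as in Theorem 1. Put $w_i=k^{2000^i/T}$ for $0\le i\le100$. Thus $w_0=x^{1/u}$ and $w_{100}=k$.

**Proposition 8.** *There exist*

- *$w\in\{w_0,\dots,w_{99}\}$, with $W:=w^{2000}\le k$;*
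- *coprime integers $M\le x^{1/50}$ and $L_1\le x^w$ with no prime factor above $W$;*
- *a divisor $m$ of $M$ and a unit $\tau_1$ modulo $ML_1$;*
- *integers $A_1,\dots,A_t\in(W/2,(x+1)/W]$;*
- *a set $\mathcal Q$ of primes in $(x/\log x,x]$, all of one colour,*

*with the following properties.*

(a) *Each $p\in\mathcal Q$ has a designated factorization $p+1=m\,a_1(p)\cdots a_t(p)$ with $A_j\le a_j(p)<2A_j$. Moreover $\delta:=|\mathcal Q|/(A_1\cdots A_t)\ge x^{-o(1)}$.*

(b) *Each $p\in\mathcal Q$ has $P^+(p-1)\le w$ and $p\equiv\tau_1\pmod M$. The $[2,W]$-part $g$ of $p^2-1$ divides $ML_1$, and $p\equiv\tau_1\pmod g$.*

(c) *$|\mathbb E_{\mathcal Q}\chi|\le1/3$ for every nonprincipal $\chi$ modulo $L_1$.*

*Proof.* Apply Lemma 7 to the $t$ disjoint intervals $(x^{\varepsilon^{j+1}},x^{\varepsilon^j}]$, $1\le j\le t$. They all lie above $k$, and $C_0\varepsilon t\le1/4$. By (A) and (1), there are therefore $\gg x/\log x$ primes $p\in(x/\log x,x]$ such that
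$$P^+(p-1)\le w_0,\qquad\Omega(p^2-1)\le\xi,$$
and $p+1$ has at least $t$ prime factors above $k$. We pass to subsets in four steps.

*Step 1.* For each such $p$ there is $i\le99$ for which the $(w_i,w_{i+1}]$-part $m(p)$ of $p+1$ is at most $(x+1)^{1/100}$. Keep the primes with the most popular $i$, and put $w=w_i$.

*Step 2.* Write $(p+1)/m(p)=a_1(p)\cdots a_t(p)$ with every $a_j(p)>W$. Keep the primes with the most popular combination of colour and dyadic ranges $[A_j,2A_j)$, where the $A_j$ are powers of 2. This loses a factor $(\log x)^{O(1)}$.

*Step 3.* Give each prime $r\in(z,w]$ an independent random sign $\sigma_r$. Keep $p$ if $p\equiv\sigma_r\pmod r$ for every such $r$ dividing $p^2-1$. Each $p$ is kept with probability at least $2^{-\xi}$. So we may fix signs for which at least $2^{-\xi}x(\log x)^{-O(1)}$ primes remain.

*Step 4.* Classify these primes by the $([2,z]\cup(w,W])$-part $M$ of $p^2-1$ and by $c=p\bmod M$. We have $M\le z^\xi m(p)\le x^{1/50}$. Since $c^2\equiv1\pmod M$, each $M$ admits at most $2^{\xi+1}$ values of $c$. Since $\sum_{M\le x}1/M\ll\log x$ and $4<e^2$, some class $\mathcal Q_0$ has at least $e^{-2\xi}x/M$ elements. On this class $m(p)$ is a constant $m$, namely the $(w,W]$-part of $M$.

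Lemma 6 now gives $\mathcal Q$ and $L_1$ satisfying (c). Let $\tau_1$ be $c$ modulo $M$, and $\sigma_r$ modulo the full power of each prime $r$ dividing $L_1$. Then (b) holds, because an odd prime power dividing $p^2-1$ divides $p-1$ or $p+1$. Finally $A_1\cdots A_t\le(x+1)/m$, so $\delta\gg e^{-2\xi}z^{-\xi}=x^{-o(1)}$. ∎

From now on put
$$N=\lceil w^2\rceil,\qquad h=\lceil2\log x\rceil.$$
Then $2^h\ge x$. Both $\log x$ and $1/\delta$ are $N^{o(1)}$.

## 5. Characters modulo one large prime

A *ratio* is a rational number $\prod_{p\in S}p^{\pm1}$ whose support $S$ is a nonempty set of at most $N^2$ primes in $(x/\log x,x]$. A *block* is a list $R_1,\dots,R_h$ of ratios with disjoint supports. A prime $q\le x/\log x$ is *bad* for the block if some nonprincipal character $\psi$ modulo $q$ satisfies
$$|\psi(R_j)-1|\le N^{-6}\qquad(1\le j\le h).\tag{2}$$

**Lemma 9.** *For every block and every $Y\in[W,x/\log x]$, at most $Y/N^2$ primes $q\le Y$ are bad.*

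*Proof. Characters of large order.* For $J\subseteq\{1,\dots,h\}$ put $R_J=\prod_{j\in J}R_j$. By orthogonality,
$$Z_q:=\sum_{\psi\bmod q}\prod_{j=1}^h\Big|\frac{1+\psi(R_j)}2\Big|^2=\frac{q-1}{4^h}\,\#\{(J,J'):R_J\equiv R_{J'}\bmod q\}.$$
For $J\ne J'$, the numerator of $R_J-R_{J'}$ is nonzero and has absolute value at most $x^{2hN^2}$. It therefore has $O(N^2\log^2x)$ prime factors. Hence
$$\sum_{q\le Y}Z_q\ll Y\big(Y2^{-h}+N^2\log^2x\big)\ll YN^2\log^2x.$$

Suppose (2) holds for some $\psi$ of order greater than $N^5$. The characters $\psi^i$ with $0\le i\le N^5$ are distinct and satisfy $|\psi^i(R_j)-1|\le1/N$. Each contributes at least $(1-N^{-2})^h\ge1/2$ to $Z_q$. So $Z_q\ge N^5/2$, which happens for only $O(YN^{-3}\log^2x)$ primes $q\le Y$.

*Characters of small order.* Suppose (2) holds for a nonprincipal $\psi$ of order at most $N^5$. A root of unity other than 1 of order at most $N^5$ is at distance at least $4N^{-5}$ from 1. So $\psi(R_j)=1$ for all $j$.

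Let $\ell\le N^5$ be a prime dividing the order of $\psi$. Then $q\equiv1\pmod\ell$, and every $R_j$ is an $\ell$th power modulo $q$. As in Hooley's work on Artin's conjecture, it follows that $q$ splits completely in
$$K_\ell=\mathbb Q(\zeta_\ell,R_1^{1/\ell},\dots,R_h^{1/\ell}).$$

The $R_j$ are independent modulo $\ell$th powers in $\mathbb Q^\times$. They remain so in $\mathbb Q(\zeta_\ell)^\times$, since the degree of that field is prime to $\ell$. Thus $[K_\ell:\mathbb Q]=(\ell-1)\ell^h\ge x$. Only $\ell$ and the primes in the supports can ramify.

By Lemma 4(ii), the number of completely split $q\le Y$ is $O(Y^{0.97}N^2\log^2x)$. Summing over $\ell\le N^5$ gives $O(Y^{0.97}N^7\log^2x)$. This is $o(Y/N^2)$, since $Y^{0.03}\ge w^{60}\ge N^{29}$. ∎

## 6. Fusing the families

**Proposition 10.** *There are a set $\mathcal P\subseteq\mathcal Q$, a multiple $L$ of $M$, and a unit $\tau$ modulo $L$ such that:*

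(i) *$|\mathcal P|\ge k^5$, $\log L\le N^{3/2}$, and no element of $\mathcal P$ divides $L$;*

(ii) *every $p\in\mathcal P$ satisfies $p^2-1\mid L$, $\ p\equiv\tau\pmod{p^2-1}$ and $p\equiv\tau\pmod M$;*

(iii) *$|\mathbb E_{\mathcal P}\chi|\le1-N^{-17}$ for every $\chi$ modulo $L$ not induced from a character modulo $M$.*

*Proof.* For each index $v=(j,i)$ with $1\le j\le t$ and $1\le i\le N$, choose an integer $X_v\in[A_j,2A_j)$ uniformly and independently. Put
$$\mathcal P=\{p\in\mathcal Q:\ a_j(p)\in\{X_{j,1},\dots,X_{j,N}\}\text{ for every }j\}.$$
Note that $2A_j<x/\log x$. We show that three events each have probability $1-o(1)$.

**Event 1: no coincidences.** For every positive integer $e$ we have $\Pr(e\mid X_v)\le2/e$. Also $A_j>W/2$ and $\sum_{q>W}q^{-2}\ll1/W$. So with probability $1-O(N^2/W)$ the $X_v$ are distinct, and $\prod_vX_v$ is not divisible by the square of any prime above $W$.

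**Event 2: characters modulo $L_1$.** For $\chi$ modulo $L_1$, define $f_\chi(a_1,\dots,a_t)$ to be $\chi(p)$ if this is the designated tuple of some $p\in\mathcal Q$, and $0$ otherwise. This is well defined because the tuple determines $p$. Put
$$F_\chi=N^{-t}\sum_{i_1,\dots,i_t}f_\chi(X_{1,i_1},\dots,X_{t,i_t}).$$
Its mean is $\delta\,\mathbb E_{\mathcal Q}\chi$, and changing one $X_v$ changes it by at most $2/N$. McDiarmid's inequality [Mc], applied to the real and imaginary parts, gives
$$\Pr\big(|F_\chi-\delta\,\mathbb E_{\mathcal Q}\chi|>\delta/10\big)\le4\exp\big(-\delta^2N/(800t)\big).$$
There are at most $e^{w\log x}$ characters, while $\delta^2N\ge w^{2-o(1)}$. So with probability $1-o(1)$ no such deviation occurs.

Together with Event 1 and Proposition 8(c), this gives
$$|\mathcal P|\ge0.9\,\delta N^t,\qquad|\mathbb E_{\mathcal P}\chi|\le\frac{1/3+0.1}{0.9}<\frac12\quad\text{for nonprincipal }\chi\bmod L_1.\tag{3}$$

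**Event 3: the large primes.** Fix $v=(j,i)$ and condition on all the variables except $X_v$. Define $\mathcal P_v\subseteq\mathcal P$ in the same way as $\mathcal P$, but using only these other variables. Put
$$G_v=\lfloor|\mathcal P_v|/(hN^2)\rfloor,$$
and choose $hG_v$ disjoint groups of $N^2$ primes from $\mathcal P_v$. For each positive integer $b\le2A_j/W$ put
$$L_{v,b}=ML_1\,b\prod_{v'\ne v}X_{v'}.$$
This number is coprime to every element of $\mathcal Q$, and $\log L_{v,b}\le N^{3/2}$.

A group has $2^{N^2}>(N^2+1)L_{v,b}$ subsets. So two distinct subsets have the same size and the same product modulo $L_{v,b}$. The quotient of their products is a ratio
$$R=\prod p^{e_p}\qquad\text{with}\qquad R\equiv1\pmod{L_{v,b}},\qquad\sum e_p=0.\tag{4}$$
Choose one such ratio from each group, and arrange the ratios into $G_v$ blocks. All these choices depend only on $b$ and the variables other than $X_v$.

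Call $q$ *$(v,b)$-bad* if it is bad for more than half of these blocks. By Lemma 9 with $Y=2A_j/b$, at most $4A_j/(bN^2)$ primes $q\le2A_j/b$ are $(v,b)$-bad. So the probability that $X_v=bq$ for some $b$ and some $(v,b)$-bad prime $q>W$ is at most
$$\frac1{A_j}\sum_{b\le2A_j/W}\frac{4A_j}{bN^2}\ll\frac{\log x}{N^2}.$$
There are $tN$ indices $v$. With probability $1-o(1)$, this happens for none of them.

**Verification of (i) and (ii).** Fix an outcome in which all three events hold. Let $L_2$ be the $(W,\infty)$-part of $\prod_vX_v$, which is squarefree. Put
$$L=ML_1L_2,\qquad\tau\equiv\tau_1\pmod{ML_1},\qquad\tau\equiv-1\pmod{L_2}.$$
By (3), $|\mathcal P|\ge N^{t-1}\ge w_0^{5T}=k^5$. Also $\log L\ll N\log x$, and all prime factors of $L$ are below $x/\log x$. This proves (i).

For $p\in\mathcal P$, the $(W,\infty)$-part of $p^2-1$ divides $a_1(p)\cdots a_t(p)$. It therefore divides both $L_2$ and $p+1$. With Proposition 8(b), this proves (ii).

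**Verification of (iii).** Factor $\chi$ into components modulo $M$, $L_1$ and $L_2$. The first component is constant on $\mathcal P$. If the third is principal, then the second is not, and (3) applies.

Otherwise $\chi$ has a nonprincipal component $\psi$ modulo some prime $q\mid L_2$. Choose $v$ with $q\mid X_v$ and write $X_v=bq$. Then $L/q$ divides $L_{v,b}$, so $\chi(R)=\psi(R)$ for every ratio in (4). By Event 3, at least $G_v/2$ of these ratios satisfy $|\chi(R)-1|>N^{-6}$.

Choose $\zeta$ with $|\zeta|=1$ and $\bar\zeta\,\mathbb E_{\mathcal P}\chi=|\mathbb E_{\mathcal P}\chi|$. Let $R$ be one of these ratios, with support $S$. Since $\sum e_p=0$,
$$N^{-6}<\Big|\prod_{p\in S}(\bar\zeta\chi(p))^{e_p}-1\Big|\le\sum_{p\in S}|\chi(p)-\zeta|.$$
As $|S|\le N^2$, Cauchy–Schwarz gives $\sum_{p\in S}|\chi(p)-\zeta|^2\ge N^{-14}$.

By (3), $|\mathcal P\setminus\mathcal P_v|\le N^{t-1}=o(|\mathcal P|)$, so $G_v\ge|\mathcal P|/(2hN^2)$. The supports are disjoint, and hence
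$$2\big(1-|\mathbb E_{\mathcal P}\chi|\big)=\frac1{|\mathcal P|}\sum_{p\in\mathcal P}|\chi(p)-\zeta|^2\ge\frac{N^{-16}}{4h}\ge2N^{-17}.\qquad∎$$

**Proof of Theorem 1.** Apply Lemma 5 to Proposition 10 with $\eta=N^{-17}$. Its hypotheses hold because $k\ge W\ge N^{999}$ and $|\mathcal P|\ge k^5$. We obtain at least $k^{5k}/(2L\,k!)\ge k^k$ products $n$ of $k$ distinct primes of $\mathcal P$ with $n\equiv\tau^k\pmod L$. By (ii), $n\equiv p^k\pmod{p^2-1}$ for every $p\mid n$. ∎

## 7. Proof of Theorem 2

Given a large $X$, take the largest $k$ of the required parity with $k^{Bk}\le X$. Theorem 1 then gives at least $k^k\ge X^{1/(2B)}$ integers up to $X$.

For even $k$ they satisfy $p^2-1\mid n-1$, which proves part 3. For odd $k$ they satisfy
$$n\equiv p\pmod{p^2-1}\qquad(p\mid n).\tag{5}$$
Thus $p-1\mid n-1$ and $p+1\mid n+1$, which proves part 2. It remains to choose a colouring for which these numbers pass the test.

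**The test** [BFW, §§3 and 6]. Let $D$ be the first term of $5,-7,9,-11,\dots$ with $(D/n)=-1$. The number $n$ is rejected if an earlier term reveals a proper factor. Put $(P,Q)=(5,5)$ if $D=5$, and $(P,Q)=(1,(1-D)/4)$ otherwise.

Let $U_j=(\alpha^j-\beta^j)/(\alpha-\beta)$ and $V_j=\alpha^j+\beta^j$, where $\alpha,\beta$ are the roots of $y^2-Py+Q$. Write $n-1=2^sd$ and $n+1=2^{s'}d'$ with $d,d'$ odd. The conditions, all modulo $n$, are:

- **(T1)** $2^d\equiv1$, or $2^{2^id}\equiv-1$ for some $0\le i<s$;
- **(T2)** $U_{d'}\equiv0$, or $V_{2^id'}\equiv0$ for some $0\le i<s'$;
- **(T3)** $V_{n+1}\equiv2Q$;
- **(T4)** $Q^{(n+1)/2}\equiv Q\cdot(Q/n)$.

The original test consists of (T1) and (T2). The strengthened test consists of all four.

**The colouring.** For a prime $p\in(x/\log x,x]$, let $D,P,Q$ be the parameters that the test assigns to $p$. We first show that $|D|\le(\log x)^{80}$.

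For odd $a$, put $a^*=(-1)^{(a-1)/2}a$. The sequence above lists $a^*$ for odd $a\ge5$, and $\chi(a)=(a^*/p)$ is a nonprincipal real character modulo $4p$. Put $Y=(\log x)^{40}$. If $\chi(r)=1$ for all primes $5\le r\le Y^2$, then $\sum_a\Lambda(a)\chi(a)e^{-a/Y}\sim Y$, contradicting Lemma 4(i). This proves the bound. In particular $p\nmid2QD$.

The roots $\alpha$ and $\beta=\alpha^p$ lie in $\mathbb F_{p^2}^\times$, and the order of $\gamma=\alpha/\beta$ divides $p+1$. Give $p$ the colour
$$\big(D,\ (Q/p),\ v_2(\operatorname{ord}_p2),\ v_2(\operatorname{ord}\gamma)\big),$$
where $v_2$ is the 2-adic valuation. This uses $O((\log x)^{82})$ colours.

**Verification.** Let $n$ come from Theorem 1 with this colouring and with $k$ odd. Let $(D,\sigma,e,e')$ be the common colour of its prime factors.

Every term $D'$ before $D$ has $(D'/p)=1$ for all $p\mid n$, so $(D'/n)=1$. Also $(D/n)=(-1)^k=-1$. So the test finds no factor and assigns to $n$ the same parameters $D,P,Q$. Since $n$ is squarefree, it suffices to check each congruence modulo every $p\mid n$, with the same choice of $i$ for all $p$.

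*(T1).* Since $p-1\mid n-1$, the element $2^d$ has order exactly $2^e$ modulo $p$, and $e\le s$. If $e=0$, then $2^d\equiv1$. Otherwise $2^{2^{e-1}d}\equiv-1$.

*(T2).* Since $p+1\mid n+1$, the element $\gamma^{d'}$ has order exactly $2^{e'}$, and $e'\le s'$. If $e'=0$, then $U_{d'}\equiv0$. Otherwise $\gamma^{2^{e'-1}d'}=-1$, so $V_{2^{e'-1}d'}\equiv0$.

*(T3).* By (5), $\alpha^{n+1}=\alpha^{p+1}=Q$, and likewise $\beta^{n+1}=Q$.

*(T4).* By (5), $(n-1)/2\equiv(p-1)/2\pmod{p-1}$. So $Q^{(n-1)/2}\equiv\sigma=\sigma^k=(Q/n)$ modulo $p$.

Thus the composite number $n$ passes the strengthened test. ∎

**Limitations.** The exponent $c$ is extremely small, and the proof exhibits no numerical example. The discriminant $D$ is found by the pigeonhole principle. So the argument does not settle the variant of the problem that also demands $n\equiv\pm2\pmod5$, that is, $D=5$.
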